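\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\Sm}{\mathbb S}
\newcommand{\I}{\mathbb I}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\sG}{\mathscr G}
\newcommand{\sL}{\mathscr L}
\newcommand{\dif}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\begin{document}

\title{Sharp regularity thresholds for stochastic Hamiltonian flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the differentiability of the drift that is needed for strong well-posedness of
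$$
\dif X_t=V_t\,\dif t,\qquad \dif V_t=b_t(X_t,V_t)\,\dif t+\sigma_t(X_t,V_t)\,\dif W_t .
$$
Let $\sigma$ be bounded and uniformly non-degenerate with $\nabla\sigma\in L^\infty_tL^p$, where $p$ is large. The equation has a unique strong solution for every $b$ with $(\I-\Delta_x)^{\alpha/2}(\I-\Delta_v)^{\beta/2}b\in L^p$ if and only if $\alpha\geq\max\{\frac12,\frac{2-\beta}3\}$. Except possibly when $\alpha=\beta=\frac12$, the solutions then form a weakly differentiable flow of homeomorphisms. Sufficiency for $\beta=0$ is a theorem of X.~Zhang. In H\"older spaces the threshold in $x$ is $\frac12$ for forces $b_t(x)$ and $\frac23$ for general drifts, and strong well-posedness holds at both endpoints.
\end{abstract}

\keywords{Kinetic SDE, pathwise uniqueness, velocity averaging, Zvonkin's transformation, Morrey estimate, non-existence of strong solutions}
\maketitle

\section{Introduction}

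Fix $T>0$. The position and velocity $Z_t=(X_t,V_t)$ of a randomly forced particle obey the degenerate stochastic differential equation (SDE)
\begin{equation}\label{SDE}
\dif X_t=V_t\,\dif t,\qquad \dif V_t=b_t(Z_t)\,\dif t+\sigma_t(Z_t)\,\dif W_t,\qquad Z_0=z=(x,v)\in\R^{2d}.
\end{equation}
Here $W$ is a $d$-dimensional Brownian motion, and $b,\sigma$ are Borel functions on $[0,T]\times\R^{2d}$ with values in $\R^d$ and $\R^d\otimes\R^d$. With $a=\frac12\sigma\sigma^*$, the generator is
$$
\sL^{a,b}_t=a_t:\nabla_v^2+v\cdot\nabla_x+b_t\cdot\nabla_v .
$$
Solutions are required to satisfy $\int_0^T|b_t(Z_t)|\dif t<\infty$ a.s. Uniqueness of a strong solution means pathwise uniqueness among all such solutions.

For non-degenerate noise, strong well-posedness requires no differentiability of the drift \cite{Zv,Ve,KR}. For \eqref{SDE} the same is true of weak well-posedness; see \cite{Zh}, and \cite{RZ,CHZ,JKY} for Kato, distributional and Morrey drifts. The strong theory, however, is built around the exponent $\frac23$ in the position variable. Chaudru de Raynal \cite{Ch} treated drifts that are H\"older continuous in $v$ and H\"older continuous of order greater than $\frac23$ in $x$. Wang and Zhang \cite{WZ} weakened this to a H\"older--Dini condition of order $\frac23$. For $\sigma=\I$, Fedrizzi, Flandoli, Priola and Vovelle \cite{FFPV} assumed more than $\frac23$ of an $x$-derivative in $L^p$. Zhang \cite[Theorem 1.1]{Zh} reached the Sobolev endpoint: he constructed a weakly differentiable flow of homeomorphisms when $(\I-\Delta_x)^{1/3}b\in L^p$ and $\nabla\sigma\in L^\infty_tL^p$ with $p>4d+2$. The same exponent appears for chains of equations \cite{CHM}, in anisotropic Besov spaces \cite{HLL}, and even for forces depending only on the position \cite{Pr}.

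We show that $\frac23$ is optimal for general drifts, but that regularity in $v$ lowers it as far as $\frac12$, and no further. Write $J^\alpha_x=(\I-\Delta_x)^{\alpha/2}$, $J^\beta_v=(\I-\Delta_v)^{\beta/2}$ and $\LL^p=L^p([0,T]\times\R^{2d})$. For $\alpha,\beta\geq0$, let $\Sm^{\alpha,\beta}_p$ be the space of dominating mixed smoothness with norm
$$
\|f\|_{\Sm^{\alpha,\beta}_p}:=\|J_x^\alpha J_v^\beta f\|_{\LL^p},
\qquad\text{and set}\qquad
\alpha_*(\beta):=\max\Big\{\frac12,\frac{2-\beta}3\Big\}.
$$
Our hypothesis on the diffusion coefficient has the same form as in \cite{Zh}: for some $K\geq1$ and all $t,z,\xi$,
\begin{equation}\tag{$\mathbf H_p$}\label{H}
K^{-1}|\xi|\leq|\sigma_t^*(z)\xi|\leq K|\xi|,\qquad \|\nabla\sigma_t\|_p\leq K .
\end{equation}
We always have $p>4d+2$, and we take the version of $\sigma_t$ that is H\"older continuous of order $1-2d/p$.

\begin{theorem}\label{Main}
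Let $\beta\geq0$, $\beta\neq\frac12$, $\alpha=\alpha_*(\beta)$ and $p>\frac{4d+2}{3\alpha-1}$. Assume \eqref{H} and $b\in\Sm^{\alpha,\beta}_p$. Then \eqref{SDE} has a unique strong solution $Z_t(z)$ for every $z$. It has a version that is continuous in $(t,z)$ and has the following properties.
\begin{enumerate}[{\bf (A)}]
\item Almost surely, $z\mapsto Z_t(z)$ is a homeomorphism of $\R^{2d}$ for all $t\in[0,T]$.
\item Almost surely these maps are weakly differentiable, and for every $q\geq1$,
$$
\operatorname*{ess\,sup}_z\E\sup_{t\leq T}|\nabla Z_t(z)|^q<\infty .
$$
\item Let $\sigma^n,b^n$ be the mollifications of $\sigma,b$ in $z$ at scale $1/n$, and let $Z^n$ be the corresponding solution. For every $q\geq1$ there is a constant $C$, independent of $n$ and $z$, such that
$$
\E\sup_{t\leq T}|Z^n_t(z)-Z_t(z)|^q\leq C\big(\|b^n-b\|_{\LL^p}^q+n^{-q}\big).
$$
\end{enumerate}
\end{theorem}

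For $\beta=0$ this is \cite[Theorem 1.1]{Zh}, with the same range of $p$ and with $n^{-q}$ in place of $n^{(2d/p-1)q}$. For every $\beta>0$ it requires less than $\frac23$ of a derivative in $x$.

Strong well-posedness persists in larger endpoint spaces, and at the excluded value $\beta=\frac12$. Put $\delta_hf(x,v):=f(x+h,v)-f(x,v)$.

\begin{theorem}\label{End}
Let $\beta\geq0$, $\alpha=\alpha_*(\beta)$ and $p>\frac{4d+2}{3\alpha-1}$. Assume \eqref{H} and one of the following:
\begin{enumerate}[(i)]
\item $\beta\neq\frac12$ and $\|J_v^\beta b\|_{\LL^p}+\sup_{h\neq0}|h|^{-\alpha}\|\delta_hJ_v^\beta b\|_{\LL^p}<\infty$;
\item $\beta=\frac12$ and $b\in\Sm^{1/2,1/2}_p$.
\end{enumerate}
Then \eqref{SDE} has a unique strong solution for every $z$.
\end{theorem}

Localization gives a statement for H\"older coefficients.

\begin{corollary}\label{Cor}
Let $\sigma$ satisfy the first condition in \eqref{H} and be locally Lipschitz in $z$, uniformly in $t$. Let $|b_t(z)|\leq K(1+|z|)$. Assume that one of the following holds uniformly for $(t,z)$ in bounded sets:
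\begin{enumerate}[(i)]
\item $b$ is $\frac23$-H\"older continuous in $x$;
\item $b$ is $C^1$ in $v$, and $b,\nabla_vb$ are bounded and $\frac12$-H\"older continuous in $x$.
\end{enumerate}
Then \eqref{SDE} has a unique strong solution for every $z$.
\end{corollary}

\begin{proof}
Take $\chi_R\in C_c^\infty(\R^{2d})$ equal to $1$ on $\{|z|\leq R\}$. The coefficients $\sigma_t(z\chi_R(z))$ and $\chi_Rb$ satisfy the hypotheses of Theorem \ref{End}(i) for all large $p$, with $\beta=0$ in the first case and $\beta=1$ in the second. Hence \eqref{SDE} has a unique strong solution up to the exit time from each ball. Linear growth rules out explosion.
\end{proof}

Case (ii) includes the Langevin drift $F_t(x)-v$ and the Lorentz force $E_t(x)+v\times B_t(x)$ with $F,E,B\in L^\infty_tC^{1/2}_x$. Case (i) needs neither a Dini condition nor continuity in $v$.

The proofs use Zvonkin's transformation, which calls for a bound on $\nabla_x\nabla_vu$, where $u$ solves the backward equation with source $b$. The usual bound is in $L^\infty$ or in $L^p$ with $p$ large. But it suffices to integrate $|\nabla_x\nabla_vu|^2$ along trajectories, and for this an $L^2$ estimate on every kinetic cylinder is enough. In $L^2$ one can use velocity averaging, which goes back to Golse, Lions, Perthame and Sentis \cite{GLPS}; see also \cite{Bo}. An oscillation of frequency $N$ in $x$ resonates only with the velocities in a slab of width $N^{-1/3}$, and a source that is regular in $v$ cannot concentrate on such a slab. A related gain for deterministic Newton equations with $H^{3/4}$ forces was found by Champagnat and Jabin \cite{CJ}. Under the hypotheses of Theorem \ref{End} the estimate diverges logarithmically. This loss can be absorbed, in the spirit of uniqueness theorems for log-Lipschitz coefficients \cite{FZ}.

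Our last result shows that the differentiability exponents cannot be lowered.

\begin{theorem}\label{Sharp}
Let $d\geq1$ and $\sigma=\I$. There are bounded Borel drifts $b^{(0)}_t(x)$ and $b^{(1)}_t(x,v)$ with the following properties.
\begin{enumerate}[(i)]
\item $b^{(0)}\in L_t^\infty C^\alpha(\R^d)$ for all $\alpha<\frac12$, and $b^{(1)}\in L_t^\infty C^\alpha(\R^{2d})$ for all $\alpha<\frac23$.
\item Let $\chi\in C_c^\infty(\R^{2d})$, $1<p<\infty$ and $\alpha,\beta\geq0$. Then $\chi b^{(0)}\in\Sm_p^{\alpha,\beta}$ if $\alpha<\frac12$, and $\chi b^{(1)}\in\Sm_p^{\alpha,\beta}$ if $3\alpha+\beta<2$.
\item For $z=0$ and for almost every $z$, the following holds. Let $\iota\in\{0,1\}$, and let $\chi\in C_b^\infty(\R^{2d})$ equal $1$ near $z$. Then \eqref{SDE} with drift $\chi b^{(\iota)}$ has a weak solution that is unique in law, but pathwise uniqueness fails and there is no strong solution.
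\end{enumerate}
\end{theorem}

Thus, for $p>8d+4$, strong well-posedness holds throughout $\Sm_p^{\alpha,\beta}$ if and only if $\alpha\geq\alpha_*(\beta)$. It holds for all forces $b_t(x)$ in $L_t^\infty C_x^\alpha$ if and only if $\alpha\geq\frac12$, and for all drifts in $L^\infty_{t,v}C_x^\alpha$ if and only if $\alpha\geq\frac23$.

The proof of Theorem \ref{Sharp} separates two solutions scale by scale, using a rapidly refreshed random drift and the Berry--Esseen theorem. This strategy is due to Hess-Childs and Rowan \cite{HR}, who used it for first order equations in the plane with Brownian or fractional noise. Our version alternates random kicks with free flight, and works already for $d=1$.

\begin{remark}\rm
The preprint \cite{LPP} announced strong well-posedness for kinetic SDEs with drifts of any positive H\"older exponent. By Theorem \ref{Sharp}, no such statement holds for drifts that are merely measurable in time. Our examples do depend on time, and we make no sharpness claim for autonomous drifts. Nor do we claim that the range of $p$ is optimal, or that {\bf (A)}--{\bf (C)} hold in the setting of Theorem \ref{End}. The mixed integrability conditions of \cite{HLL} and the more general degenerate structures of \cite{Ch,WZ,CHM} are not considered here.
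\end{remark}

Section 2 collects analytic tools, including the averaging lemma. Section 3 proves the Morrey estimate for the backward equation, and Section 4 a matching estimate of Krylov's type. Theorems \ref{Main} and \ref{End} are proved in Section 5, and Theorem \ref{Sharp} in Section 6. The Appendix contains a Gronwall lemma and a maximal inequality.

Convention: $A\lesssim B$ means $A\leq CB$, and $A\asymp B$ means $A\lesssim B\lesssim A$. We write $\|\cdot\|_p$ for the norm of $L^p(\R^{2d})$, $\|\cdot\|_\infty$ for the supremum over all variables, and $B_r$ for the centred ball of radius $r$ in $\R^d$. We also put
$$
Q:=4d+2,\qquad \cT:=\partial_t+v\cdot\nabla_x,\qquad \theta_t(x,v):=(x+tv,v).
$$

\section{Preliminaries}

Let $D_x^\mu=(-\Delta_x)^{\mu/2}$. For $\mu\in(0,1)$ and $p\in(1,\infty)$ we use the standard facts \cite{St}
\begin{equation}\label{facts}
\begin{gathered}
D_x^\mu f=-c_{d,\mu}\int_{\R^d}\delta_hf\,\frac{\dif h}{|h|^{d+\mu}},\\
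\|J_x^\mu f\|_p\asymp\|f\|_p+\|D_x^\mu f\|_p,\qquad \|\delta_hf\|_p\lesssim|h|^\mu\|J_x^\mu f\|_p,
\end{gathered}
\end{equation}
and their analogues in $v$. The constants are locally uniform in $\mu$. Set
$$
\|G\|_{C_v^\mu}:=\|G\|_\infty+\sup_{x,\,v\neq v'}\frac{|G(x,v)-G(x,v')|}{|v-v'|^\mu}.
$$

\begin{lemma}\label{mult}
Let $0<\alpha<\alpha'<1$ and $0\leq\beta<\beta'<1$. If $\|G\|_{C_v^{\beta'}}\leq1$ and $\|\delta_hG\|_{C_v^{\beta'}}\leq|h|^{\alpha'}$ for all $h$, then
$$
\|J_x^\alpha J_v^\beta(Gf)\|_p\leq C\|J_x^\alpha J_v^\beta f\|_p .
$$
The constant is locally uniform in $\beta\in(0,\beta')$.
\end{lemma}

\begin{proof}
By \eqref{facts},
\begin{equation}\label{Leib}
D_x^\alpha(Gf)=G\,D_x^\alpha f-c_{d,\alpha}\int_{\R^d}(\delta_hG)\,f(\cdot+h,\cdot)\,\frac{\dif h}{|h|^{d+\alpha}} .
\end{equation}
The same identity in $v$, with Minkowski's inequality, shows that $\|J_v^\beta(Ff)\|_p\lesssim\|F\|_{C_v^{\beta'}}\|J_v^\beta f\|_p$ for any $F$. (For $\beta=0$ this is trivial.) Apply this bound to $Gf$ and to each term of \eqref{Leib}, and use $\int(1\wedge|h|^{\alpha'})|h|^{-d-\alpha}\dif h<\infty$.
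\end{proof}

The semigroup generated by $\Delta_v+v\cdot\nabla_x$ is $P_tf=(\rho_t*f)\circ\theta_t$, where $\rho_t(x,v)=t^{-2d}\rho_1(t^{-3/2}x,t^{-1/2}v)$ and $\rho_1$ is a non-degenerate centred Gaussian density. The next lemma is where the curve $\alpha_*$ comes from.

\begin{lemma}\label{aver}
Let $\beta\in[0,1)\setminus\{\frac12\}$, $\alpha=\alpha_*(\beta)$, $p>Q/(3\alpha-1)$ and $t_1\in(0,1]$. Let $g$ be compactly supported in $[0,t_1]\times\R^{2d}$, with spatial derivatives of all orders in $L^p$. Then $w_t=\int_t^{t_1}P_{s-t}D_x^{1-\alpha}g_s\,\dif s$, which solves
$$
\cT w+\Delta_vw=-D_x^{1-\alpha}g,\qquad w_{t_1}=0,
$$
satisfies, with norms taken over $[0,t_1]\times\R^{2d}$,
$$
\|w\|_\infty\leq C_{d,p,\alpha}\|g\|_{L^p},\qquad
\|\nabla_vw\|_{L^2}\leq 12\,|1-2\beta|^{-1/2}\|J_v^\beta g\|_{L^2}.
$$
\end{lemma}

\begin{proof}
By scaling, $\|D_x^{1-\alpha}\rho_t\|_{p'}=Ct^{-3(1-\alpha)/2-2d/p}$, where $p'=p/(p-1)$. This function of $t$ belongs to $L^{p'}(0,1)$ exactly when $Q/p<3\alpha-1$. H\"older's inequality gives the first bound.

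For the second, take Fourier transforms in $(x,v)$. Fix $(\xi,\eta)$ with $N:=|\xi|>0$, and put
$$
y(t)=\hat w_t(\xi,\eta-t\xi),\qquad \phi(t)=\hat g_t(\xi,\eta-t\xi),\qquad m(t)=1+|\eta-t\xi|^2 .
$$
Then $y'=(m-1)y-N^{1-\alpha}\phi$ and $y(t_1)=0$. Multiplying by $\bar y$, integrating, and using $t_1\leq1$, we get
\begin{equation}\label{ode}
\mathcal E^2:=\sup_{t\leq t_1}|y|^2+\int_0^{t_1}m|y|^2\leq5N^{1-\alpha}\int_0^{t_1}|\phi||y| .
\end{equation}
Note that $1-\alpha=(1+\min\{\beta,\frac12\})/3$. Hence $m^{-\beta}\leq N^{-2(1-\alpha)}m$ wherever $m>N^{2/3}$. On the remaining set of times, the substitution $r=\eta\cdot\xi/N-tN$ gives
$$
\int_{\{m\leq N^{2/3}\}}m^{-\beta}\dif t\leq\frac1N\int_{|r|\leq N^{1/3}}\frac{\dif r}{(1+r^2)^\beta}\leq\frac4{|1-2\beta|}N^{-2(1-\alpha)} .
$$
Therefore $\int m^{-\beta}|y|^2\leq5|1-2\beta|^{-1}N^{-2(1-\alpha)}\mathcal E^2$. The Cauchy--Schwarz inequality in \eqref{ode} now yields
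$$
\mathcal E^2\leq125\,|1-2\beta|^{-1}\int_0^{t_1}m^\beta|\phi|^2 .
$$
Integrate over $(\xi,\eta)$ and use Plancherel's theorem.
\end{proof}

For variable coefficients we need only the basic $L^p$ theory. For $\gamma\in(0,1)$ put
$$
\|u\|_{\cC^{1+\gamma}}:=\|u\|_\infty+\sup_t\|\nabla_vu_t\|_{C_v^\gamma}
+\sup_{h\neq0}\bigg(\frac{\|\delta_hu\|_\infty}{|h|^{(1+\gamma)/3}}+\frac{\|\delta_h\nabla_vu\|_\infty}{|h|^{\gamma/3}}\bigg).
$$

\begin{theorem}[Zhang]\label{Lp}
Assume \eqref{H} with $p>Q$. Let $0<\gamma<1-Q/p$ and $\gamma_1=(1-\gamma-Q/p)/2$. For $\lambda\geq1$ and $f\in\LL^p$, the equation
$$
\cT u+a:\nabla_v^2u-\lambda u+f=0,\qquad u_T=0,
$$
has a unique solution with $u,\nabla_v^2u\in\LL^p$. It satisfies
$$
\|u\|_{\LL^p}+\|\nabla_v^2u\|_{\LL^p}+\lambda^{\gamma_1}\|u\|_{\cC^{1+\gamma}}\leq C(d,p,\gamma,K,T)\|f\|_{\LL^p}.
$$
\end{theorem}

\begin{proof}
Since $a$ is uniformly elliptic and uniformly H\"older continuous in $z$, \cite[Theorem 3.4]{Zh} gives existence, uniqueness and the $\LL^p$ bounds. For $0\leq s<2-2/p$ it also gives
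$$
\|J_x^{s/3}u_t\|_p+\|J_v^su_t\|_p\lesssim\lambda^{-(1-1/p-s/2)}\|f\|_{\LL^p}.
$$
Take $s=1+\gamma+4d/p$, and split $u_t$ into Littlewood--Paley blocks with frequencies $1+|\xi|^{1/3}+|\eta|\asymp2^j$. By Bernstein's inequality, the $j$-th block is bounded by $C2^{-j(1+\gamma)}\lambda^{-\gamma_1}\|f\|_{\LL^p}$. Each $v$-derivative costs a factor $2^j$ and each $x$-derivative a factor $2^{3j}$. Summing over $j$ gives the $\cC^{1+\gamma}$ bound.
\end{proof}

Finally, let $R_r:=B_{r^3}\times B_r$. For $\eps\in(0,1)$ we use the kinetic Morrey norm
$$
[\phi]_\eps:=\sup_{s\in[0,T),\ z_0\in\R^{2d},\ 0<r\leq1}r^{-4d-2\eps}\int_s^{(s+r^2)\wedge T}\!\!\int_{z_0+R_r}|\phi_t(\theta_{t-s}z)|\,\dif z\,\dif t .
$$
Related conditions are imposed on the drift itself in \cite{RZ,JKY}. The norm increases with $\eps$. Since $\theta_t$ preserves volume, H\"older's inequality gives
\begin{equation}\label{LqM}
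[\phi]_\eps\lesssim\|\phi\|_{\LL^q}\qquad\text{if }\eps\leq1-Q/p\text{ and }q\in[p/2,\infty].
\end{equation}

\section{Morrey estimates for kinetic Fokker--Planck equations}

In Sections 3--5 we fix $\alpha\in[\frac12,\frac23]$ and $p>Q/(3\alpha-1)$. We may then fix $\beta'$ and $\gamma$ with
$$
2-3\alpha<\beta'<\gamma<1-Q/p,\qquad\text{and set}\qquad \eps:=(3\alpha+\gamma-2)/12 .
$$
Thus $0<\eps<\frac1{12}$ and $\eps\leq3\alpha-1-Q/p\leq1-Q/p$. We let
\begin{equation}\label{beta}
\beta=2-3\alpha\quad\text{if }\alpha>\tfrac12,\qquad\qquad \beta\in\big(\tfrac12,\tfrac14+\tfrac{\beta'}2\big]\quad\text{if }\alpha=\tfrac12 .
\end{equation}
This is no restriction in Theorems \ref{Main} and \ref{End}(i), because lowering $\beta$ within $(\frac12,\infty)$ weakens their hypotheses.

Let $\cA(\kappa)$ be the class of pairs $(\sigma,b)$ that satisfy \eqref{H} with $K=\kappa$ and
$$
\|b\|_{\LL^p}\leq\kappa,\qquad \|\delta_hb\|_{\LL^p}\leq\kappa|h|^\alpha\quad\text{for all }h\in\R^d .
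$$
Call a pair \emph{smooth} if all spatial derivatives of $\sigma$ are bounded and all spatial derivatives of $b$ belong to $\LL^p$. For a smooth pair put
$$
\Lambda:=1+|1-2\beta|^{-1/2}\|b\|_{\Sm_p^{\alpha,\beta}} .
$$
Constants in Sections 3--5 may depend on $d,p,\alpha,\kappa,T$ and on moment exponents. Unless we say otherwise, they depend neither on $\Lambda$ nor on the choice of $\beta$ in \eqref{beta}. This matters for Theorem \ref{End}.

\begin{theorem}\label{PDE}
There are constants $\lambda\geq1$ and $C$ such that, for every smooth pair in $\cA(\kappa)$, the system
\begin{equation}\label{Zv}
\partial_tu+\sL_t^{a,b}u-\lambda u+b=0,\qquad u_T=0,
\end{equation}
has a solution with bounded spatial derivatives of all orders, and
\begin{gather}
\|\nabla_vu\|_\infty\leq\tfrac12,\qquad \|u\|_\infty+\|\nabla_xu\|_\infty+\|\nabla_v^2u\|_{\LL^p}\leq C,\label{first}\\
\big[\,|\nabla_x\nabla_vu|^2\,\big]_\eps\leq C\Lambda^2 .\label{Morrey}
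\end{gather}
\end{theorem}

\subsection{H\"older estimates}
We have $\|b\cdot\nabla_vU\|_{\LL^p}\leq\kappa\|U\|_{\cC^{1+\gamma}}$. By Theorem \ref{Lp} and the contraction principle, for large $\lambda$ and every $f\in\LL^p$ the equation $\partial_tU+\sL^{a,b}_tU-\lambda U+f=0$, $U_T=0$, has a solution with
\begin{equation}\label{res}
\|U\|_{\LL^p}+\|\nabla_v^2U\|_{\LL^p}+\lambda^{\gamma_1}\|U\|_{\cC^{1+\gamma}}\lesssim\|f\|_{\LL^p}.
\end{equation}
It is unique among functions for which the left side is finite. Let $u$ be the solution for $f=b$, and fix $\lambda$ so large that $\|\nabla_vu\|_\infty\leq\frac12$.

Since the pair is smooth, we may apply \eqref{res} repeatedly to difference quotients. We first take $x$-derivatives, which commute with $\cT$, and then argue by induction on the number of $v$-derivatives, using $[\partial_{v_i},\cT]=\partial_{x_i}$. It follows that all spatial derivatives of $u$ lie in $\LL^p\cap\LL^\infty$. We use this only qualitatively, to justify the computations below.

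Put $G:=\I+\nabla_vu$, so that \eqref{Zv} reads
\begin{equation}\label{Zv2}
\cT u+a:\nabla_v^2u=\lambda u-Gb .
\end{equation}

\begin{lemma}\label{Holder}
The bounds \eqref{first} hold. Moreover,
$$
\|\delta_h\nabla_xu\|_\infty\lesssim|h|^{4\eps},\qquad \|Gb\|_{\Sm_p^{\alpha,\beta}}\lesssim\|b\|_{\Sm_p^{\alpha,\beta}} .
$$
\end{lemma}

\begin{proof}
All of \eqref{first} except the bound on $\nabla_xu$ follows from \eqref{res}.

{\bf (a)} We first show that
\begin{equation}\label{diff}
\|\delta_hu\|_{\cC^{1+\gamma}}\lesssim|h|^\alpha .
\end{equation}
We may assume $|h|\leq1$. The function $\delta_hu$ solves the same equation as $u$, with source
$$
f^h=G(\cdot+h,\cdot)\,\delta_hb+\delta_ha:\nabla_v^2u(\cdot+h,\cdot).
$$
The first term is $O(|h|^\alpha)$ in $\LL^p$. Since $\|\delta_ha\|_\infty\lesssim|h|^{1-2d/p}\leq|h|^{1/2}$, estimate \eqref{res} gives $\|\delta_h\nabla_v^2u\|_{\LL^p}\lesssim|h|^{1/2}$. Hence $\nabla_v^2u$ is bounded in $L^p_{t,v}(W^{1/3,p}_x)$. As $p>3d$, Sobolev's embedding gives
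$$
\int_0^T\!\!\int_{\R^d}\sup_x|\nabla_v^2u_t(x,v)|^p\,\dif v\,\dif t\lesssim1 .
$$
On the other hand, the Gagliardo--Nirenberg inequality in $v$ and H\"older's inequality in $x$ give
$$
\sup_v\|\delta_ha_t(\cdot,v)\|_{L^p(\R^d)}\lesssim\|\delta_ha_t\|_p^{1-d/p}\|\nabla_v\delta_ha_t\|_p^{d/p}\lesssim|h|^{1-d/p}\leq|h|^\alpha .
$$
Together these bounds show that $\|f^h\|_{\LL^p}\lesssim|h|^\alpha$, and \eqref{diff} follows from \eqref{res}.

{\bf (b)} By \eqref{diff}, $\|\delta_h^2u\|_\infty\lesssim|h|^{\alpha+(1+\gamma)/3}=|h|^{1+4\eps}$. Since $u$ is bounded, the characterization of H\"older spaces by second differences shows that $u_t(\cdot,v)$ is bounded in $C^{1+4\eps}(\R^d)$, uniformly in $(t,v)$. This gives both assertions about $\nabla_xu$.

{\bf (c)} Estimate \eqref{diff} also gives $\|\delta_h^2G\|_\infty\lesssim|h|^{\alpha+\gamma/3}$ and $\|\delta_h^2G_t\|_{C_v^\gamma}\lesssim|h|^\alpha$. By interpolation for $|h|\leq1$, and by $\|G_t\|_{C_v^\gamma}\lesssim1$ for $|h|>1$,
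$$
\|\delta_h^2G_t\|_{C_v^{\beta'}}\lesssim|h|^{\alpha'},\qquad \alpha':=\alpha+(\gamma-\beta')/3\in(\alpha,1).
$$
Iterating $\delta_h=\frac12\delta_{2h}-\frac12\delta_h^2$ gives $\delta_hG=-\sum_{j\geq0}2^{-j-1}\delta^2_{2^jh}G$. Hence $\|\delta_hG_t\|_{C_v^{\beta'}}\lesssim|h|^{\alpha'}$, and Lemma \ref{mult} applies.
\end{proof}

\subsection{Proof of Theorem \ref{PDE}}
It remains to prove \eqref{Morrey}. Fix $i,j$ and let $w=\partial_{x_i}u^j$. Differentiating \eqref{Zv2} gives
$$
\cT w+a:\nabla_v^2w=-D_x^{1-\alpha}g+e,
$$
where $g:=\partial_{x_i}D_x^{\alpha-1}(Gb)^j$ and $e:=\lambda w-\partial_{x_i}a:\nabla_v^2u^j$. By Lemma \ref{Holder} and the boundedness of Riesz transforms,
\begin{equation}\label{ge}
\|J_v^\beta g\|_{\LL^p}\lesssim\|b\|_{\Sm_p^{\alpha,\beta}},\qquad \|e\|_{\LL^\infty+\LL^{p/2}}\lesssim1 .
\end{equation}
Fix $s<T$, $z_0=(x_0,v_0)$ and $r\leq1$. Put $t_1=\min\{1,(T-s)/r^2\}$ and $\mathcal D=[0,t_1]\times B_3\times B_3$. For any function $\phi$ define
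$$
\tilde\phi_t(x,v):=\phi_{s+r^2t}(x_0+r^2tv_0+r^3x,\ v_0+rv),\qquad t\in[0,t_1].
$$
Then $\|\tilde\phi\|_{L^q}\leq r^{-Q/q}\|\phi\|_{\LL^q}$, and
\begin{equation}\label{scaled}
\cT\tilde w+\tilde a:\nabla_v^2\tilde w=-D_x^{1-\alpha}g^*+r^2\tilde e,\qquad g^*:=r^{3\alpha-1}\tilde g .
\end{equation}
By \eqref{facts}, \eqref{ge} and the choice of $\eps$,
\begin{equation}\label{small}
\|J_v^\beta g^*\|_{L^p}\lesssim r^\eps\|b\|_{\Sm_p^{\alpha,\beta}},\qquad
\|r^2\tilde e\|_{L^1(\mathcal D)}\lesssim r^\eps,\qquad
\|\nabla_v\tilde a\|_{L^2(\mathcal D)}\lesssim1 .
\end{equation}

{\bf (a)} We claim that the oscillation of $\tilde w$ on $\mathcal D$ is $O(r^\eps)$. Consider $\bar u_t(x,v)=u^j_t(x_0+(t-s)v_0+x,v_0+v)$ on $[0,T]\times B_4\times B_4$. This function and its spatial gradient are bounded. Also, $\partial_t\bar u+v\cdot\nabla_x\bar u$ is the corresponding translate of $\cT u^j$, which is bounded in $L^p$ on this domain by \eqref{Zv2}. So $\bar u$ is bounded in $W^{1,p}$ in all $2d+1$ variables, uniformly in $s$ and $z_0$. Since $p>4d+2$, it is bounded in $C^{1/2}$.

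By Lemma \ref{Holder}, the difference quotient of $\bar u$ in $x_i$ with step $\ell\leq1$ differs from $\partial_{x_i}\bar u$ by $O(\ell^{4\eps})$. The set $[s,s+r^2t_1]\times B_{3r^3}\times B_{3r}$ has diameter $O(r)$, so the oscillation of $\partial_{x_i}\bar u$ on it is $O(r^{1/2}/\ell+\ell^{4\eps})$. Taking $\ell=r^{1/4}$ proves the claim.

{\bf (b)} Next we remove the singular source. Let $\chi\in C_c^\infty(B_5)$ equal $1$ on $B_4$, and put $g^0=\chi(x)\chi(v)g^*$. Multiplication by $\chi$ maps the Bessel potential space $H_p^\beta(\R^d)$ into $H_2^\beta(\R^d)$, uniformly in $\beta\in[0,1]$, by interpolation between $\beta=0$ and $\beta=1$. With H\"older's inequality in $(t,x)$ this gives
$$
\|g^0\|_{L^p}+\|J_v^\beta g^0\|_{L^2}\lesssim r^\eps\|b\|_{\Sm_p^{\alpha,\beta}} .
$$
Let $w^0$ be the function that Lemma \ref{aver} associates with $g^0$. Then
\begin{equation}\label{w0}
\|w^0\|_\infty+\|\nabla_vw^0\|_{L^2}\lesssim\Lambda r^\eps .
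\end{equation}
For $(t,x,v)\in\mathcal D$, the function $(g^*-g^0)_t(\cdot,v)$ vanishes within distance $1$ of $x$. By \eqref{facts} and H\"older's inequality,
\begin{equation}\label{tail}
|D_x^{1-\alpha}(g^*-g^0)_t(x,v)|\lesssim\|g^*_t(\cdot,v)\|_{L^p(\R^d)} .
\end{equation}
Let $c$ be the value of $\tilde w$ at the origin, and set $y=\tilde w-c-w^0$. On $\mathcal D$, equation \eqref{scaled} becomes
\begin{equation}\label{y}
\cT y+\operatorname{div}_v(\tilde a\nabla_v\tilde w-\nabla_vw^0)=(\operatorname{div}_v\tilde a)\cdot\nabla_v\tilde w+E,
\end{equation}
where $E=r^2\tilde e-D_x^{1-\alpha}(g^*-g^0)$. By step (a) and \eqref{small}--\eqref{tail},
$$
\|y\|_{L^\infty(\mathcal D)}+\|E\|_{L^1(\mathcal D)}\lesssim\Lambda r^\eps .
$$

{\bf (c)} Take $\zeta\in C_c^\infty(B_3\times B_3)$ equal to $1$ on $B_2\times B_2$, and let $I=\|\zeta\nabla_v\tilde w\|_{L^2(\mathcal D)}$. Testing \eqref{y} with $\zeta^2y$ gives
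$$
\int_{\mathcal D}\nabla_v(\zeta^2y)\cdot(\tilde a\nabla_v\tilde w-\nabla_vw^0)
=\frac12\int_{\mathcal D}\zeta^2\,\cT(y^2)-\int_{\mathcal D}\zeta^2y\big((\operatorname{div}_v\tilde a)\cdot\nabla_v\tilde w+E\big).
$$
We have $\nabla_v(\zeta^2y)=\zeta^2\nabla_v\tilde w-\zeta^2\nabla_vw^0+2\zeta y\nabla_v\zeta$. By ellipticity and \eqref{w0}, the left side is at least
$$
C^{-1}I^2-C\Lambda r^\eps I-C\Lambda^2r^{2\eps}.
$$
After integration by parts, the first term on the right is $O(\|y\|^2_{L^\infty(\mathcal D)})$, including the boundary terms at $t=0$ and $t=t_1$. The second is $O(\Lambda r^\eps I+\Lambda^2r^{2\eps})$. Hence $I\lesssim\Lambda r^\eps$.

Since $\theta_t(B_1\times B_1)\subset B_2\times B_2$ for $t\in[0,1]$, undoing the scaling gives
$$
\int_s^{(s+r^2)\wedge T}\!\!\int_{z_0+R_r}|\nabla_vw_t|^2(\theta_{t-s}z)\,\dif z\,\dif t\leq r^{Q-2}I^2\lesssim\Lambda^2r^{4d+2\eps}.
$$
This is \eqref{Morrey}.\qed

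\section{Krylov's type estimate in Morrey spaces}

Let $(\sigma,b)\in\cA(\kappa)$, not necessarily smooth. We use two known results.

First, $\sigma$ is uniformly elliptic and uniformly continuous in $z$, and $b\in\LL^p$ with $p>Q$. By \cite[Theorem 4.5]{Zh}, equation \eqref{SDE} therefore has a weak solution from every initial time and point, and it is unique in law.

Second, $\sigma$ is uniformly H\"older continuous in $z$. By \cite[Theorem 1.1]{DM} (see also \cite{CMPZ}), the Markov process $\bar Z$ that solves \eqref{SDE} with $b=0$ has a transition density satisfying
\begin{equation}\label{Gauss}
\mathsf p(s,z;t,z')\leq\frac C{(t-s)^{2d}}\exp\bigg(-\frac{|x'-x-(t-s)v|^2}{C(t-s)^3}-\frac{|v'-v|^2}{C(t-s)}\bigg).
\end{equation}

\begin{theorem}\label{Kry}
Let $Z$ be any solution of \eqref{SDE} on $[s,T]$, with a possibly random initial value $Z_s$. For $\mu\in(0,1)$, $m\geq1$, $t\in[s,T]$ and Borel $\phi$,
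$$
\bigg\|\int_s^t|\phi_\tau(Z_\tau)|\,\dif\tau\bigg\|_{L^m(\Omega)}\leq C_{m,\mu}[\phi]_\mu(t-s)^\mu .
$$
If $[\phi]_\mu\leq M$, then $\E\exp\int_s^T|\phi_\tau(Z_\tau)|\,\dif\tau\leq C_{M,\mu}$.
\end{theorem}

\begin{proof}
By conditioning we may assume that $Z_s=z$ is deterministic.

{\bf (a)} Consider $\bar Z$ first. For $r\leq1$ and $r^2/4\leq\tau-s\leq r^2$, \eqref{Gauss} implies
$$
\mathsf p\big(s,z;\tau,\theta_{\tau-s}(z+(x',v'))\big)\leq Cr^{-4d}\exp\big(-(|x'|^2r^{-6}+|v'|^2r^{-2})/C\big).
$$
Covering $\R^{2d}$ by a lattice of translates of $R_r$, we see that this range of times contributes at most $C[\phi]_\mu r^{2\mu}$ to $\E\int|\phi_\tau(\bar Z_\tau)|\dif\tau$. If $t-s\leq1$, sum over $r=2^{-j}(t-s)^{1/2}$, $j\geq0$. By the Markov property, we obtain for all $s\leq s'\leq t\leq T$
$$
\E\bigg(\int_{s'}^t|\phi_\tau(\bar Z_\tau)|\,\dif\tau\,\bigg|\,\mathscr F_{s'}\bigg)\leq C[\phi]_\mu(t-s')^\mu .
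$$
Khasminskii's argument now applies. For an integer $m$, expanding the $m$-th power as an ordered integral bounds the conditional $m$-th moment by $m!\,(C[\phi]_\mu(t-s')^\mu)^m$. Summing the exponential series on short intervals and iterating gives the exponential bound.

{\bf (b)} By \eqref{LqM}, step (a) applies to every multiple of $|\sigma^{-1}b|^2\in\LL^{p/2}$. Hence the stochastic exponential of $\int_s^\cdot(\sigma^{-1}b)_\tau(\bar Z_\tau)\cdot\dif W_\tau$ is a martingale with bounded second moment. By Girsanov's theorem and uniqueness in law, $\bar Z$ has the law of $Z$ under the tilted measure. The Cauchy--Schwarz inequality transfers both estimates to $Z$.
\end{proof}

Taking $\phi=b$ and using Burkholder's inequality, we obtain
\begin{equation}\label{mom}
\E\sup_{t\in[s,T]}|Z_t-\theta_{t-s}Z_s|^m\leq C_m,\qquad m\geq1 .
\end{equation}

\section{Proofs of Theorems \ref{Main} and \ref{End}}

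Both theorems rest on a comparison between a smooth equation and a possibly rough one.

\begin{lemma}\label{comp}
Let $(\sigma,b),(\sigma',b')\in\cA(\kappa)$, and suppose that $(\sigma,b)$ is smooth, with associated number $\Lambda$. Let $Z,Z'$ solve the respective equations on $[s,T]$ with the same Brownian motion, and let $Z_s-Z_s'$ be deterministic. For every $q\geq1$ there is a nonnegative increasing process $A$ such that
\begin{gather}
\Big\|\sup_{t\in[s,T]}e^{-A_t}|Z_t-Z_t'|\Big\|_{L^q(\Omega)}\lesssim|Z_s-Z_s'|+\|b-b'\|_{\LL^p}+\|\sigma-\sigma'\|_{\LL^p},\label{c1}\\
\|A_t\|_{L^m(\Omega)}\leq C_m\Lambda^2(t-s)^{\eps/2},\qquad \E e^{mA_T}\leq C_{m,\Lambda}\qquad(m\geq1),\label{c2}
\end{gather}
where $C_{m,\Lambda}$ is increasing in $\Lambda$. If the two pairs coincide and $Z_s\neq Z_s'$, then also
\begin{equation}\label{c3}
\Big\|\sup_{t\in[s,T]}e^{-A_t}|Z_t-Z_t'|^{-1}\Big\|_{L^q(\Omega)}\lesssim|Z_s-Z_s'|^{-1}.
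\end{equation}
\end{lemma}

\begin{proof}
Let $u$ be given by Theorem \ref{PDE} for the smooth pair. Put $H_t(x,v)=v+u_t(x,v)$ and $\Theta=G\sigma$. We apply the same transformation to both processes. By \eqref{Zv} and It\^o's formula,
\begin{align*}
\dif H_t(Z_t)&=\lambda u_t(Z_t)\,\dif t+\Theta_t(Z_t)\,\dif W_t,\\
\dif H_t(Z_t')&=(\lambda u+e^{(1)})_t(Z_t')\,\dif t+(\Theta+e^{(2)})_t(Z_t')\,\dif W_t,
\end{align*}
where $e^{(1)}=G(b'-b)+(a'-a):\nabla_v^2u$ and $e^{(2)}=G(\sigma'-\sigma)$. By \eqref{first}, H\"older's inequality and \eqref{LqM},
\begin{equation}\label{err}
[e^{(1)}]_\eps+\big[|e^{(2)}|^2\big]_\eps^{1/2}\lesssim\|b-b'\|_{\LL^p}+\|\sigma-\sigma'\|_{\LL^p}.
\end{equation}
Let $D_t=(X_t-X_t',\,H_t(Z_t)-H_t(Z_t'))$. By \eqref{first}, $|D_t|\asymp|Z_t-Z_t'|$, and by \eqref{mom} its supremum has all moments. Write $\dif D_t=\mu_t\dif t+\Sigma_t\dif W_t$. By \eqref{first} and \eqref{point},
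$$
|\mu_t|\leq\Gamma_t|D_t|+|e_t^{(1)}(Z_t')|,\qquad |\Sigma_t|\leq\Gamma_t|D_t|+|e_t^{(2)}(Z_t')|,
$$
where
$$
\Gamma_t:=C\big(1+\cM|\nabla\Theta_t|(Z_t)+\cM|\nabla\Theta_t|(Z_t')\big)\geq1
$$
and $\cM$ is the local maximal operator of the Appendix. Since $|\nabla\Theta|\lesssim|\nabla\sigma|+|\nabla_v^2u|+|\nabla_x\nabla_vu|$, Theorem \ref{PDE}, \eqref{LqM} and Lemma \ref{max} give
$$
\big[(\cM|\nabla\Theta|)^2\big]_{\eps/2}\lesssim\Lambda^2 .
$$
Set $A_t=(2q+2)\int_s^t\Gamma_\tau^2\dif\tau$. Theorem \ref{Kry} gives \eqref{c2}. Estimate \eqref{c1} follows from Lemma \ref{Gron}, Theorem \ref{Kry} and \eqref{err}. Solutions of a smooth equation that start at different points never meet, so Lemma \ref{Gron} also gives \eqref{c3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
In this proof constants may also depend on $\beta$ and $\|b\|_{\Sm_p^{\alpha,\beta}}$. We have $\|\sigma^n-\sigma\|_\infty\lesssim n^{2d/p-1}$ and $\|\sigma^n-\sigma\|_{\LL^p}\lesssim n^{-1}$. By \eqref{facts}, there are $\kappa$ and $n_0$ such that $(\sigma,b)$ and the smooth pairs $(\sigma^n,b^n)$, $n\geq n_0$, belong to $\cA(\kappa)$. The corresponding numbers $\Lambda$ are bounded in $n$.

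Let $(Z,W)$ be any weak solution, and let $Z^n$ be driven by the same $W$. For $n\geq n_0$, \eqref{c1}, \eqref{c2} and the Cauchy--Schwarz inequality give {\bf (C)}. For $n<n_0$ it follows from \eqref{mom} and $\|b_t^n\|_\infty\lesssim n^{2d/p}\|b_t\|_p$, after enlarging the constant. Thus every weak solution is the limit of the strong solutions $Z^n$. This proves pathwise uniqueness and, since a weak solution exists, strong existence.

Next apply Lemma \ref{comp} to $Z^n(z)$ and $Z^n(z')$, and let $n\to\infty$ using Fatou's lemma. For every real $q$ and $z\neq z'$ we get
\begin{equation}\label{two}
\E\sup_{t\leq T}|Z_t(z)-Z_t(z')|^q\leq C_q|z-z'|^q,
\end{equation}
and the same bound holds for $Z^n$, uniformly in $n\geq n_0$. Since $|\theta_tz|\asymp|z|$, \eqref{mom} gives
\begin{equation}\label{one}
\E\sup_{t\leq T}(1+|Z_t(z)|)^q\leq C_q(1+|z|)^q,\qquad q\in\R .
\end{equation}
Kolmogorov's criterion and \eqref{two} provide a jointly continuous version.

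Assertion {\bf (A)} follows from \eqref{two} and \eqref{one} by Kunita's argument \cite[Section 4.5]{Ku}. Namely, Kolmogorov's criterion shows that $|Z_t(z)-Z_t(z')|^{-1}$ is continuous off the diagonal, and that $(1+|Z_t(z)|)^{-1}$ extends continuously by $0$ to $z=\infty$. So each $Z_t$ extends to a continuous injection of the sphere $\R^{2d}\cup\{\infty\}$ into itself that fixes $\infty$. Such a map is a homeomorphism.

For {\bf (B)}, put $g_n(z)=\sup_t|\nabla Z_t^n(z)|$. By \eqref{two} for $Z^n$, we have $\E g_n(z)^q\leq C_q$ for all $q\geq1$. A subsequence converges weakly in $L^2(\Omega\times B)$, for every ball $B\subset\R^{2d}$, to a function $g$ with $\operatorname*{ess\,sup}_z\E g(z)^q\leq C_q$. For $\varphi\in C_c^\infty(\R^{2d})$, {\bf (C)} lets us pass to the limit in
$$
\sup_{t\leq T}\Big|\int Z_t^n\otimes\nabla\varphi\,\dif z\Big|\leq\int g_n|\varphi|\,\dif z .
$$
Using a countable dense family of $\varphi$, we conclude that almost surely every $Z_t$ is weakly differentiable, with $|\nabla Z_t|\leq g$.
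\end{proof}

\begin{proof}[Proof of Theorem \ref{End}]
{\bf (a)} For a suitable $\kappa$ and all large $n$, we construct smooth pairs $(\sigma^n,b^n)\in\cA(\kappa)$ whose numbers $\Lambda_n$ satisfy
\begin{equation}\label{log}
\|b^n-b\|_{\LL^p}+\|\sigma^n-\sigma\|_{\LL^p}\leq C2^{-n/2},\qquad \Lambda_n^2\leq Cn .
\end{equation}
Here and below $C$ may depend on $b$, but not on $n$. Let $\sigma^n$ be the mollification of $\sigma$ at scale $2^{-n}$.

In case (i), mollify $b$ in $x$ at scale $2^{-n}$. This changes it by $O(2^{-n\alpha})$ in $\LL^p$. Then mollify in $v$ at a scale so small that the further change is at most $2^{-n}$. If $\Pi_j$ denote the Littlewood--Paley blocks in $x$, the hypothesis gives
$$
\|\Pi_jJ_v^\beta b^n\|_{\LL^p}\leq C2^{-j\alpha}\min\{1,2^{n-j}\}.
$$
Since $p\geq2$, the Littlewood--Paley and Minkowski inequalities yield
$$
\|b^n\|^2_{\Sm_p^{\alpha,\beta}}\lesssim\sum_{j\geq0}2^{2j\alpha}\|\Pi_jJ_v^\beta b^n\|_{\LL^p}^2\leq Cn .
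$$

In case (ii), mollify $b$ in both variables at scale $2^{-n}$. By \eqref{facts}, $\|b^n-b\|_{\LL^p}\leq C2^{-n/2}$. We use Section 3 with $\alpha=\frac12$ and with $\beta_n=\frac12+\frac1n$ in place of $\beta$. For $f^n=J_x^{1/2}J_v^{1/2}b^n$ we have $\|f^n\|_{\LL^p}\leq C$ and $\|J_v^1f^n\|_{\LL^p}\leq C2^n$. Complex interpolation gives
$$
\|b^n\|_{\Sm_p^{1/2,\beta_n}}=\|J_v^{1/n}f^n\|_{\LL^p}\leq C .
$$
As $|1-2\beta_n|^{-1}=n/2$, \eqref{log} holds in this case too.

{\bf (b)} Let $Z$ be a solution of \eqref{SDE}, and fix $0\leq s<t\leq T$. Let $Z^n$ solve the $n$-th smooth equation on $[s,T]$ with $Z_s^n=Z_s$. Apply Lemma \ref{comp} with $q=1$, and call the increasing process $A^n$. By \eqref{c2} with $m=4/\eps$ and \eqref{log},
$$
\PP(A_t^n>n/4)\leq C(t-s)^2 .
$$
Hence, for every $\delta>0$, \eqref{c1} gives
\begin{equation}\label{near}
\PP\Big(\sup_{[s,t]}|Z-Z^n|>\delta\Big)\leq C(t-s)^2+C\delta^{-1}e^{n/4}2^{-n/2}.
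\end{equation}
The last term tends to zero as $n\to\infty$.

Now let $Z'$ be a second solution with the same Brownian motion and the same initial point. On $\{Z_s=Z_s'\}$ the approximations of $Z$ and $Z'$ coincide. Apply \eqref{near} to both, and let $n\to\infty$ and then $\delta\to0$. This gives
$$
\PP\big(Z_s=Z_s',\ Z\not\equiv Z'\text{ on }[s,t]\big)\leq C(t-s)^2 .
$$
Summing over a partition of $[0,T]$ into $k$ equal intervals, we get $\PP(Z\not\equiv Z')\leq CT^2/k$ for every $k$. So pathwise uniqueness holds. Weak existence and the Yamada--Watanabe theorem complete the proof.
\end{proof}

\section{Proof of Theorem \ref{Sharp}}

We describe the construction for $d=1$. For $d>1$ we use the drift $(b_t(x_1,v_1),0,\dots,0)$, for which the first coordinates form a closed system.

Fix $\iota\in\{0,1\}$, and put $\nu=1-\iota/3$ and $t_k=1/k$. For $k\geq2$, \emph{stage $k$} is the interval $[t_k,t_{k-1})$. Its parameters, whose dependence on $k$ we suppress, are
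$$
N=2^k,\qquad n=\lceil N^\nu\rceil,\qquad h=k^{-12}N^{-\nu},\qquad A=\frac{k^4}{Nh\sqrt n},\qquad s_j=t_k+jh .
$$
They satisfy
\begin{equation}\label{par}
A\leq k^{16}N^{-1+\nu/2},\qquad nh\leq2k^{-12},\qquad \ell:=t_{k-1}-s_n\in[\tfrac12k^{-2},1].
\end{equation}
Let $\psi=(\psi_{k,j})$ be independent uniform phases in $[0,2\pi)$, independent of $W$. Define
\begin{equation}\label{drift}
b_t(x,v)=A\cos\big(\psi_{k,j}+N(x-\iota(t-s_j)v)\big),\qquad t\in[s_j,s_{j+1}),\quad 0\leq j<n,
\end{equation}
and $b_t=0$ at all other times. Each stage thus consists of $n$ kicks followed by a free flight of duration $\ell$.

The wave \eqref{drift} has frequency $N$ in $x$ and at most $\iota N^{1/3}$ in $v$. Therefore, for $\chi\in C_c^\infty$,
$$
\|b_t\|_{C^\alpha}\lesssim AN^\alpha,\qquad \|J_x^\alpha J_v^\beta(\chi b_t)\|_p\lesssim AN^{\alpha+\iota\beta/3}.
$$
The second bound holds because $(1+|\xi|)^{-\alpha}(1+|\eta|)^{-\beta}J_x^\alpha J_v^\beta(\chi e^{i(\xi\cdot x+\eta\cdot v)})$ is a modulation of a function that stays in a bounded subset of the Schwartz space. Now $1-\nu/2$ equals $\frac12$ for $\iota=0$ and $\frac23$ for $\iota=1$. So \eqref{par} shows that $b$ is bounded and satisfies (i) and (ii), uniformly in the phases.

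For $M\geq2$, let $Z$ and $Z'$ solve \eqref{SDE} with $\sigma=1$ and the Lipschitz drift $b_t\mathbf 1_{t\geq t_M}$. They are driven by the same $W$ and start from $z+(\pi2^{-M},0)$ and $z$ respectively. Put $Y=X-X'$ and $U=V-V'$. In the next lemma, the probability is taken over both $W$ and $\psi$.

\begin{lemma}\label{sep}
There is a constant $C=C(z)$ such that
$$
\PP\big(|Y_{t_k}|<k^{-2}2^{-k}\big)\leq C/k\qquad\text{for all }2\leq k\leq M .
$$
\end{lemma}

\begin{proof}
We write $O_2(\delta)$ for a random variable whose $L^2$ norm is at most $C(z)\delta$. Fix a stage $k\leq M$. Let $\sG_j$ be generated by the whole path $W$ and by the phases used before time $s_j$. Then $Z_{s_j}$ and $Z_{s_j}'$ are $\sG_j$-measurable, and $\psi_j:=\psi_{k,j}$ is independent of $\sG_j$.

{\bf (a)} For $t\in[s_j,s_{j+1}]$, the equation gives
$$
\big|N(X_t-\iota(t-s_j)V_t)-NX_{s_j}-\phi_t\big|\leq2NAh^2,
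$$
where
$$
\phi_t:=N\Big((1-\iota)(t-s_j)V_{s_j}+\int_{s_j}^t(W_r-W_{s_j})\,\dif r-\iota(t-s_j)(W_t-W_{s_j})\Big).
$$
The variable $\phi_t$ is $\sG_j$-measurable. Since $V_{s_j}=O_2(1)$,
$$
\phi_t=O_2\big((1-\iota)Nh+Nh^{3/2}\big)=O_2(k^{-12}).
$$
Using $NAh=k^4/\sqrt n$, we obtain
$$
N\int_{s_j}^{s_{j+1}}b_t(Z_t)\,\dif t=\frac{k^4}{\sqrt n}\big(\cos(\psi_j+NX_{s_j})+\mu_j\big)+r_j,
$$
where $|r_j|\leq2N^2A^2h^3=2k^8h/n$ and
$$
\mu_j=\frac1h\int_{s_j}^{s_{j+1}}\big(\cos(\psi_j+NX_{s_j}+\phi_t)-\cos(\psi_j+NX_{s_j})\big)\dif t=O_2(k^{-12}).
$$
Because $\psi_j$ is uniform, the $\mu_j$ are martingale differences for $(\sG_j)$. By orthogonality and $h\leq k^{-12}$, for every $l\leq n$,
\begin{equation}\label{kick}
N\int_{s_0}^{s_l}b_t(Z_t)\,\dif t=\frac{k^4}{\sqrt n}\sum_{j<l}\cos(\psi_j+NX_{s_j})+O_2(k^{-4}).
\end{equation}
The same holds for $Z'$.

The cosines in \eqref{kick} are martingale differences too, and an incomplete kick contributes at most $k^4$. Hence $U_t-U_{t_k}=O_2(k^42^{-k})$ throughout stage $k$. Adding the stages $M,M-1,\dots,k$ and using $U_{t_M}=0$, we get $U_t=O_2(k^42^{-k})$ throughout stage $k$. By \eqref{par},
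\begin{equation}\label{frozen}
N(Y_{s_j}-Y_{s_0})=O_2(k^{-8}),\qquad j\leq n .
\end{equation}

{\bf (b)} Subtract the two versions of \eqref{kick} with $l=n$, and replace $X_{s_j}=X_{s_j}'+Y_{s_j}$ by $X_{s_j}'+Y_{s_0}$. The replacement errors are again martingale differences, so by \eqref{frozen} they contribute $O_2(k^{-4})$ in total. With $\eta_k:=2^{k-1}Y_{t_k}=NY_{s_0}/2$, we find
$$
N(U_{s_n}-U_{s_0})=-2k^4\sin(\eta_k)\,S+O_2(k^{-4}),\qquad
S:=\frac1{\sqrt n}\sum_{j<n}\sin(\psi_j+NX_{s_j}'+\eta_k).
$$
Conditionally on $\sG_j$, the $j$-th angle is uniform modulo $2\pi$. So the summands of $S$ are independent of $\sG_0$, and are i.i.d., bounded and centred, with variance $\frac12$.

During the free flight $U$ is constant, so $Y_{t_{k-1}}=Y_{s_n}+\ell U_{s_n}$. Together with \eqref{frozen}, this gives
\begin{equation}\label{rec}
\eta_{k-1}=\tfrac N4Y_{t_{k-1}}=B+LS+O_2(k^{-4}),
\end{equation}
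where $B=\frac N4(Y_{s_0}+\ell U_{s_0})$ and $L=-\frac12\ell k^4\sin\eta_k$ are $\sG_0$-measurable.

{\bf (c)} Let $E_k=\{|\sin\eta_k|\geq k^{-2}\}\in\sG_0$. On $E_k$ we have $\frac14\leq|L|\leq k^4$. Outside an event of probability $O(k^{-2})$, the error in \eqref{rec} is at most $k^{-2}$ and $|S|\leq k$. If in addition $E_{k-1}$ fails, then $S$ belongs to
$$
\mathcal J:=\big\{y\in[-k,k]:\operatorname{dist}(B+Ly,\pi\mathbb Z)\leq8k^{-2}\big\}.
$$
Condition on $\sG_0$, and suppose that $E_k$ occurs. Then $\mathcal J$ is a union of $O(k^5)$ intervals. Its measure under the Gaussian law $\mathcal N(0,\frac12)$ is $O(k^{-2})$, because a Gaussian variable whose variance is bounded below has a bounded density modulo $\pi$. By the Berry--Esseen theorem,
$$
\PP(S\in\mathcal J\mid\sG_0)\lesssim k^{-2}+k^5n^{-1/2}\lesssim k^{-2}\qquad\text{on }E_k .
$$
Thus $\PP(E_k\setminus E_{k-1})\leq Ck^{-2}$. Since $\eta_M=\pi/2$, the event $E_M$ is certain. Hence $\PP(E_k^c)\leq C\sum_{i>k}i^{-2}\leq C/k$. On $E_k$ we have $|Y_{t_k}|\geq2^{1-k}k^{-2}$.
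\end{proof}

\begin{proof}[Proof of Theorem \ref{Sharp}(iii)]
Let $p_{k,M}(z,\psi)$ be the probability in Lemma \ref{sep} conditioned on the phases. For each $z$, two applications of Fatou's lemma show that, for almost every $\psi$,
\begin{equation}\label{liminf}
\liminf_{k\to\infty}\liminf_{M\to\infty}p_{k,M}(z,\psi)=0 .
\end{equation}
By Fubini's theorem we can fix $\psi$ so that \eqref{liminf} holds for $z=0$ and for almost every $z$. Let $b^{(\iota)}$ be the resulting deterministic drift.

Fix such a point $z$, and a function $\chi$ equal to $1$ near $z$. Weak existence and uniqueness in law follow from Girsanov's theorem. Define $\hat Z^M,\hat Z'^M$ like $Z,Z'$, but with drift $\chi b^{(\iota)}\mathbf 1_{t\geq t_M}$. As the drift is bounded, they coincide with $Z,Z'$ on $[0,t_k]$ outside an event of probability at most $\delta_k$, for all $M\geq k$, where $\delta_k\to0$.

The laws of $(\hat Z^M,\hat Z'^M,W)$ are tight. The drift is bounded, and continuous in the space variables at each time. So every limit point consists of two solutions with drift $\chi b^{(\iota)}$ that start at $z$ and are driven by one Brownian motion of their joint filtration. If pathwise uniqueness held, $\hat Z^M-\hat Z'^M$ would tend to zero in probability. This would give $\liminf_Mp_{k,M}\geq1-\delta_k$ whenever $t_k\leq T$, contrary to \eqref{liminf}.

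So pathwise uniqueness fails. By Cherny's theorem \cite{Che}, uniqueness in law and the existence of a strong solution together imply pathwise uniqueness. Hence there is no strong solution.
\end{proof}

\section{Appendix}

The first lemma is a standard form of the stochastic Gronwall inequality; compare \cite[Lemma 6.1]{Zh}. We need the exponential weight to remain explicit.

\begin{lemma}\label{Gron}
Let $q\geq1$, and let $\dif D_t=\mu_t\dif t+\Sigma_t\dif W_t$ on $[s,T]$, with $D_s$ deterministic and $\E\sup_t|D_t|^q<\infty$. Suppose that
$$
|\mu|\leq\Gamma|D|+e_1,\qquad |\Sigma|\leq\Gamma|D|+e_2,
$$
for progressively measurable processes $\Gamma\geq1$ and $e_1,e_2\geq0$, and that $A_t:=(2q+2)\int_s^t\Gamma^2$ is finite. Then
$$
\E\sup_t\big(e^{-A_t}|D_t|\big)^q\leq C_q\,\E\bigg(|D_s|+\int_s^Te_1+\Big(\int_s^Te_2^2\Big)^{1/2}\bigg)^q .
$$
If $e_1=e_2=0$ and $D$ never vanishes, then also $\E\sup_t(e^{A_t}|D_t|)^{-q}\leq C_q|D_s|^{-q}$.
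\end{lemma}

\begin{proof}
Let $m=2q$ and $\xi=e^{-A}|D|$. In It\^o's formula for $\xi^m$, the terms containing $\Gamma$ add up to at most
$$
m\xi^m\big(-(m+2)\Gamma^2+\Gamma+(m-1)\Gamma^2\big)\leq0 .
$$
Hence, for a continuous local martingale $M$ with $M_s=0$,
$$
\xi_t^m\leq F_t+M_t,\qquad F_t:=|D_s|^m+m^2\int_s^t\big(\xi^{m-1}e_1+\xi^{m-2}e_2^2\big).
$$
Lenglart's inequality \cite[Chapter IV, Proposition 4.7]{RY} gives $\E\sup\xi^{m/2}\leq C\E F_T^{1/2}$. Bound $\xi$ by its supremum in $F_T$ and use Young's inequality to obtain the first estimate.

For the second, the drift of $(e^A|D|)^{-m}$ is at most
$$
m(e^A|D|)^{-m}\big(-(m+2)\Gamma^2+\Gamma+\tfrac{m+2}2\Gamma^2\big)\leq0,
$$
and Lenglart's inequality applies with $F=|D_s|^{-m}$.
\end{proof}

Let $\mathrm{Av}_\rho g(z)$ be the mean of $g$ over the Euclidean ball of radius $\rho$ centred at $z\in\R^{2d}$, and let $\cM g=\sup_{0<\rho\leq1}\mathrm{Av}_\rho|g|$. For bounded $f\in C^1(\R^{2d})$,
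\begin{equation}\label{point}
|f(z)-f(z')|\leq C_d|z-z'|\big(\|f\|_\infty+\cM|\nabla f|(z)+\cM|\nabla f|(z')\big);
\end{equation}
see \cite[Appendix A]{CD}. Euclidean balls are not adapted to the kinetic scaling, but the mismatch costs only a logarithm.

\begin{lemma}\label{max}
For $\eps\in(0,1)$ we have $[(\cM g)^2]_{\eps/2}\leq C_{d,\eps}[g^2]_\eps$.
\end{lemma}

\begin{proof}
Fix $s$, $z_0$ and $r\leq1$. Let $I=[s,(s+r^2)\wedge T]$ and $\bar g_t=|g_t|\circ\theta_{t-s}$. For $t\in I$, the linear map $\theta_{t-s}^{-1}$ has determinant $1$ and norm at most $2$. With Jensen's inequality this gives
$$
(\cM g_t)^2\circ\theta_{t-s}\lesssim\sup_{\rho\leq2}(\mathrm{Av}_\rho\bar g_t)^2
\lesssim\sup_{\rho\leq r^3}(\mathrm{Av}_\rho\bar g_t)^2+\sum_{\rho\in2^{\mathbb Z},\ r^3\leq\rho\leq2}\mathrm{Av}_\rho(\bar g_t^2).
$$
Integrate over $I\times(z_0+R_r)$. By the Hardy--Littlewood inequality, the first term contributes at most
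$$
C\int_I\int_{z_0+2R_r}\bar g^2\lesssim[g^2]_\eps\,r^{4d+2\eps},
$$
since a bounded number of translates of $R_r$ cover $2R_r$. Each term of the sum contributes an average of integrals of $\bar g^2$ over sets $I\times(z_1+R_r)$, hence at most $[g^2]_\eps\,r^{4d+2\eps}$. There are $O(\log(2/r))=O(r^{-\eps})$ such terms.
\end{proof}

\end{document}
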